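\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,array,float}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\Spin}[1]{\mathrm{Spin}(#1)}
\newcommand{\GL}{\mathrm{GL}(16,\mathbb R)}
\newcommand{\RR}{\mathbb R}
\newcommand{\OP}{\mathbb OP^2}
\newcommand{\OH}{\mathbb OH^2}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\kk}{\mathfrak k}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem*{te*}{Theorem}
\newtheorem{pr}[te]{Proposition}
\newtheorem{lm}[te]{Lemma}
\newtheorem{co}[te]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{re}[te]{Remark}

\begin{document}

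\title{$\Spin9$ and closed $8$-forms on 16-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a universal $\eps>0$ with the following property. If the canonical $8$-form of a $\Spin9$-structure on a compact manifold $M^{16}$ is pointwise $\eps$-close to a closed form, then $M$ admits a parallel $\Spin9$-structure. Hence $M$ is diffeomorphic to the Cayley projective plane, to a quotient of the Cayley hyperbolic plane, or to a flat manifold. Nothing is assumed on torsion, curvature, diameter or volume. As applications, we characterize the Cayley plane by an open condition on a closed form, and we obtain a converse to the Chern--Weil description of the canonical $8$-form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Among the groups in M.~Berger's holonomy list, $\Spin9$ is the most rigid. By the work of D.~Alekseevskii \cite{al} and of R.~Brown and A.~Gray \cite{bg}, a compact manifold with a parallel $\Spin9$-structure is, up to scale, the Cayley projective plane $\OP$, a quotient of the Cayley hyperbolic plane $\OH$, or a flat manifold. Without parallelism, $\Spin9$-structures are abundant: every parallelizable $16$-manifold has one. Each of them is determined by its canonical $8$-form $\Phi$, which goes back to \cite{be} and \cite{bg}. Algebraic expressions of $\Phi$ were given by M.~Castrill\'on L\'opez, P.~Gadea and I.~Mykytyuk \cite{cgm}, and by M.~Parton and P.~Piccinni \cite{pp}. In the latter paper $\Phi$ is identified, up to a constant, with the coefficient $\tau_4(\psi)$ of the characteristic polynomial of the matrix $\psi$ of local K\"ahler forms.

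One would like to know how far the holonomy condition can be weakened before new compact manifolds appear. Th.~Friedrich \cite{fr} organized this problem by the type of the tensor $\nabla\Phi$, and the locally conformally parallel case was studied in \cite{oppv}. Here we weaken the condition in a different way, suggested by the role of $\Phi$ as a calibration and as a characteristic form. We put no restriction on $\nabla\Phi$, and ask only that $\Phi$ be uniformly close to some closed form.

The main result of this paper is the following, see Theorem~\ref{main}.

\begin{te*}
There is $\eps>0$ such that the following holds. Let $M^{16}$ be a compact connected manifold with a $\Spin9$-structure, and suppose that there is a closed $8$-form $\Psi$ with
\begin{equation}\label{hyp}
|\Psi-\Phi|\le\eps|\Phi|
\end{equation}
at every point. Then $M$ admits a parallel $\Spin9$-structure. In particular, $M$ is diffeomorphic to $\OP$, to a compact quotient of $\OH$, or to a flat manifold.
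\end{te*}

The norms in \eqref{hyp} are those of the metric defined by $\Phi$. Thus the hypothesis says only that the closed form $\Psi$ takes values in a fixed $\GL$-invariant neighbourhood of the orbit of $\Phi$ in $\Lambda^8\RR^{16}$. This is a condition of the same nature as those defining symplectic forms and closed $\mathrm G_2$-structures. On open manifolds it obeys Gromov's $h$-principle. On compact simply connected manifolds, by the theorem, it determines the diffeomorphism type.

The perturbation results in special holonomy that we know assume more. D.~Joyce's existence theorems \cite{jo} require bounds on curvature, injectivity radius and integral norms of the error. The $C^0$-stability theorems of R.~Bamler \cite{ba} for symmetric spaces, and of C.~Li and Y.~Li \cite{ll} for $\mathrm G_2$, start from a manifold that already carries the model geometry. The pinching theorem of M.~Min-Oo and E.~Ruh \cite{mr} assumes that the curvature is close to the model, with a constant depending on the diameter. Under \eqref{hyp}, instead, the geometry may be arbitrarily rough on arbitrarily many scales, and the scale at which the symmetric space appears has to be found.

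We find it by a flow of closed forms, in the spirit of the Laplacian flow of $\mathrm G_2$-structures \cite{bx}. Ours is the gradient flow of the $L^2$-distance of $\Psi$ from the orbit. The key point is that a localized version of this energy can always be compared with its value at time zero. Consequently errors do not accumulate, however many scales are crossed.

Section~\ref{algebra} shows that the distance of a closed form from the orbit controls the torsion, and all of the curvature except the scalar curvature. The flow is constructed in Section~\ref{flow}. Section~\ref{scales} is the core of the paper: there we run the flow at each point until the scalar curvature becomes visible. In Section~\ref{models} the resulting structure is compared with the three models, using the theorem of Gromov and Ruh and methods from \cite{bi}, \cite{ba} and \cite{mr}. Section~\ref{final} contains the main theorem and its corollaries. The main symbols are collected in Table~\ref{symbols}.

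\begin{table}[H]
\centering
\begin{tabular}{|c|m{.72\textwidth}|}
\hline
\textbf{Symbol}&\textbf{Meaning}\\ \hline
$\Phi_0$, $R_0$&The invariant $8$-form of unit length, and the curvature tensor of $\OP$.\\ \hline
$\kk$, $\mm$&The algebra $\mathfrak{spin}(9)$ and its complement in $\mathfrak{so}(16)$.\\ \hline
$s$&The scalar curvature divided by $576$.\\ \hline
$\U$&A tubular neighbourhood of the orbit of $\Phi_0$, see Lemma~\ref{tube}.\\ \hline
$\Phi$, $\nu$&The components of $\Psi=\Phi+\nu\in\U$, on the orbit and normal to it.\\ \hline
$e$, $\sigma$&The energy density and its gradient, see \eqref{sigma}.\\ \hline
\end{tabular}
\caption{Symbols used in the paper.}\label{symbols}
\end{table}

\section{Preliminaries and notations}\label{prelim}

Manifolds are connected and without boundary, and forms are smooth. The letters $C,c$ denote positive universal constants, which may change from line to line.

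Let $\I_1,\dots,\I_9$ be anticommuting symmetric involutions of $\RR^{16}$. The complex structures $J_{\alpha\beta}=\I_\alpha\I_\beta$, $\alpha<\beta$, span $\kk=\mathfrak{spin}(9)$, and $\sum_J$ will denote a sum over these $36$ elements. We have $\mathfrak{so}(16)=\kk\oplus\mm$, where $\mm$ is irreducible and spanned by the triple products. The products $\I_S$, for $S\subset\{1,\dots,9\}$ with $|S|=0,1,4$, form an orthogonal basis of the symmetric endomorphisms.

The invariant $8$-forms make up a line \cite{bg}. Let $\Phi_0$ be the canonical form, normalized by $|\Phi_0|=1$, and orient $\RR^{16}$ so that $\Phi_0$ is self-dual. Its stabilizer in $\GL$ is $\Spin9$, and so is the normalizer of $\Spin9$ in $\mathrm O(16)$, cf.~\cite[Section 3]{cgm}.

\begin{de}
A \emph{$\Spin9$-structure} on $M^{16}$ is an $8$-form $\Phi$ which is linearly equivalent to $\Phi_0$ at each point. It defines a metric $g$, with Levi-Civita connection $\nabla$ and curvature $R$, an orientation, and a bundle $V^9\subset\mathrm{End}(TM)$ locally spanned by the $\I_\alpha$. It is \emph{parallel} if $\nabla\Phi=0$.
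\end{de}

The algebraic curvature tensors with values in $\kk$ are the multiples of
\[
R_0(X,Y)=\sum_J\ip{X}{JY}J ,
\]
see \cite{al}, \cite{bg}, and \cite{cgm} for this expression. The tensors $R_0$ and $-R_0$ are the curvatures of $\OP$ and $\OH$. The sectional curvatures of $R_0$ lie in $[1,4]$, its Ricci curvature is $36$ and its scalar curvature is $576$. We write $R_\Phi$ for the tensor field defined by $R_0$ on a $\Spin9$-manifold, and $s=\mathrm{scal}(g)/576$.

On symmetric $2$-tensors put $(\mathring Ru)(X,Y)=\sum_iu(R(e_i,X)Y,e_i)$. Then $(\mathring R_0u)(X,Y)=\sum_Ju(JX,JY)$. Hence $\I_S$ is an eigenvector of $\mathring R_0$, with eigenvalue
\begin{equation}\label{ring}
36-2|S|(9-|S|)=36,\ 20,\ -4\qquad\text{for }|S|=0,\ 1,\ 4 .
\end{equation}

We will use a standard consequence of the formula for Casimir eigenvalues. Let $\{C_a\}$ be an orthonormal basis of a compact Lie algebra, for an invariant inner product. On the tensor product of two irreducible modules with highest weights $\lambda,\mu$ one has
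\begin{equation}\label{casimir}
-\sum_aC_a\otimes C_a\le(\lambda,\mu).
\end{equation}
For $\kk$, with the $J_{\alpha\beta}$ orthonormal, the highest weights of $\RR^{16}$, $\kk$ and $\mm$ are $(1,1,1,1)$, $(2,2,0,0)$ and $(2,2,2,0)$.

\section{The $8$-forms near a $\Spin9$-structure}\label{algebra}

We first need to know that $d\Phi$ determines $\nabla\Phi$. The analogous facts for $\Spin7$, and for quaternionic structures in dimension at least $12$, are due to M.~Fern\'andez \cite{fe} and A.~Swann \cite{sw}.

\begin{pr}\label{korn}
For $A_1,\dots,A_{16}\in\mm$ one has $\sum_a|A_a\Phi_0|^2\le16\,|\sum_ae_a\wedge A_a\Phi_0|^2$. Hence every $\Spin9$-structure satisfies $|\nabla\Phi|\le4|d\Phi|$.
\end{pr}

\begin{proof}
Give $\mathfrak{so}(16)$ the inner product for which the elements $E_{ab}=e_a\wedge\iota_b-e_b\wedge\iota_a$, $a<b$, are orthonormal. Then $|J_{\alpha\beta}|^2=8$. The forms $\phi_a=A_a\Phi_0$ are self-dual. Traceless symmetric endomorphisms, acting as derivations, send self-dual forms to anti-self-dual ones. So the symmetric part of $e_a\wedge\iota_b$ contributes only through its trace in the following computation:
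\begin{equation}\label{wedge}
\Big|\sum_ae_a\wedge\phi_a\Big|^2=\sum_a|\phi_a|^2-\sum_{a,b}\ip{e_a\wedge\iota_b\phi_a}{\phi_b}
=\frac12\sum_a|\phi_a|^2-\frac12\sum_{a,b}\ip{E_{ab}\phi_a}{\phi_b}.
\end{equation}

By irreducibility, $\ip{A\Phi_0}{B\Phi_0}=\mu\ip AB$ on $\mm$, with $\mu>0$. For $A,B\in\mm$ put $t(E,A,B)=\ip{EA\Phi_0}{B\Phi_0}$. If $E\in\kk$, then $t(E,A,B)=\mu\ip{[E,A]}B$. If $E\in\mm$, then $t$ is skew in $A,B$, and $t(E,A,B)-t(A,E,B)=\mu\ip{[E,A]}B$. These two properties force $t(E,A,B)=\frac\mu2\ip{[E,A]}B$. Therefore, with $x=\sum e_a\otimes A_a\in\RR^{16}\otimes\mathfrak{so}(16)$,
\[
\sum_{a,b}\ip{E_{ab}\phi_a}{\phi_b}=\frac\mu2\Big\langle\Big(-\sum_{c<d}E_{cd}\otimes E_{cd}-\frac18\sum_JJ\otimes J\Big)x,x\Big\rangle
\le\frac\mu2\Big(1+\frac68\Big)|x|^2=\frac78\sum_a|\phi_a|^2 .
\]
Here \eqref{casimir} has been applied to $\mathfrak{so}(16)$ and to $\kk$. Now use \eqref{wedge}. The last assertion follows since $\nabla_a\Phi\in\mm\cdot\Phi$.
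\end{proof}

\begin{co}\label{curv}
There are equivariant linear maps $\ell_1,\dots,\ell_4$ such that every $\Spin9$-structure satisfies
\[
\nabla\Phi=\ell_1(d\Phi),\qquad R=sR_\Phi+\ell_2(\nabla^2\Phi),\qquad ds=\ell_3(\nabla^3\Phi)+\ell_4(\nabla\Phi\otimes\nabla^2\Phi).
\]
\end{co}

\begin{proof}
The first formula follows from Proposition~\ref{korn}. A curvature tensor which annihilates $\Phi$ is a multiple of $R_\Phi$. So $R-sR_\Phi$ is a linear function of $R\cdot\Phi$, which is the skew part of $\nabla^2\Phi$. The third formula follows from the second and the contracted Bianchi identity.
\end{proof}

Write $\Lambda^8\RR^{16}=\mathfrak{gl}(16,\RR)\Phi_0\oplus\N$, an orthogonal sum, and let $\pi$ be the projection on $\N$.

\begin{lm}\label{elliptic}
If $\xi\ne0$, $\xi\wedge\phi=0$ and $\pi\phi=0$, then $\phi=\xi\wedge\iota_Y\Phi_0$ for some vector $Y$.
\end{lm}

\begin{proof}
Let $\phi=A\Phi_0$, and let $S$ be the symmetric part of $A$. The structures $\Phi_t=\exp(t\ip\xi x^2A)\Phi_0$ on $\RR^{16}$ satisfy $d\Phi_t=O(t^2)$. By Corollary~\ref{curv}, the derivative of their curvature at $t=0$ is pointwise a multiple of $R_0$. This derivative is also a non-zero multiple of the Kulkarni--Nomizu product of $\xi\otimes\xi$ and $S$, which vanishes on the planes in $\xi^\perp$. So it is zero, and $S$ vanishes on $\xi^\perp\times\xi^\perp$. Subtracting a suitable $\xi\wedge\iota_Y\Phi_0$ from $\phi$, we may thus assume that $A$ is skew. Then $\phi=0$ by Proposition~\ref{korn}.
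\end{proof}

\begin{lm}\label{tube}
For some $\eps_1>0$, the map $[A,\nu]\mapsto A(\Phi_0+\nu)$ is a diffeomorphism from $\GL\times_{\Spin9}\{\nu\in\N:|\nu|<2\eps_1\}$ onto an open set $\U\subset\Lambda^8\RR^{16}$.
\end{lm}

\begin{proof}
The map is a local diffeomorphism at $[1,0]$. By equivariance it suffices to show that, if $A_i(\Phi_0+\nu_i)=\Phi_0+\nu_i'$ with $\nu_i,\nu_i'\to0$, then a subsequence of $A_i$ converges in $\GL$, necessarily to an element of $\Spin9$. Write $A_i=O_ie^{S_i}$, with $O_i$ orthogonal and $S_i$ symmetric. Taking wedge squares gives $\mathrm{tr}\,S_i\to0$, and taking norms gives $|e^{S_i}(\Phi_0+\nu_i)|\to1$.

For $S$ symmetric and any $\phi$, the function $t\mapsto|e^{tS}\phi|^2$ is convex. If $S\ne0$ is traceless, then $\ip{S\Phi_0}{\Phi_0}=0$ and $S\Phi_0\ne0$. Hence $|e^S(\Phi_0+\nu)|^2\ge1+c$ when $S$ is traceless, $|S|=1$ and $\nu$ is small. By convexity the same holds for $|S|\ge1$. So the $S_i$ are bounded.
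\end{proof}

A section $\Psi$ of the bundle with fibre $\U$ thus splits as $\Psi=\Phi+\nu$, where $\Phi$ is a $\Spin9$-structure. From now on $g$, $\nabla$, $R$, $s$, $d^*$ and all norms refer to this $\Phi$, unless another metric is indicated. We consider only sections with $|\nu|\le\eps_1$, and take $\eps_1<1/4$, so that $\frac12\vol\le\Psi\wedge\Psi\le2\,\vol$.

Both $\Phi$ and $\nu$ are smooth equivariant functions of $\Psi$, and their covariant derivatives are given by the chain rule. So Corollary~\ref{curv} has the following consequence. Let $\varrho>0$ and $\eta\le1$. At a point where $\varrho^2|s|\le1$ and $\varrho^j|\nabla^j\Psi|\le\eta$ for $1\le j\le8$, we have
\begin{equation}\label{small}
\varrho^2|R-sR_\Phi|+\sum_{j=1}^6\big(\varrho^j|\nabla^j\Phi|+\varrho^{j+2}|\nabla^js|+\varrho^{j+2}|\nabla^jR|\big)\le C\eta .
\end{equation}

\section{The gradient flow of a closed $8$-form}\label{flow}

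Define a density $e(\Psi)$ and an $8$-form $\sigma(\Psi)$ by the pointwise formulas
\begin{equation}\label{sigma}
e(\Psi)=\tfrac12|\nu|^2\vol,\qquad \frac d{dt}\Big|_{t=0}e(\Psi+t\phi)=\ip{\sigma(\Psi)}\phi\vol .
\end{equation}
Then $\sigma$ is a smooth equivariant function of $\Psi$, and $\sigma=\nu+O(|\nu|^2)$. Our flow of closed forms is
\begin{equation}\label{eq:flow}
\partial_t\Psi=-dd^*\sigma(\Psi).
\end{equation}
It is invariant under diffeomorphisms, and under the scaling $\Psi\mapsto\lambda^8\Psi$, $g\mapsto\lambda^2g$, $t\mapsto\lambda^2t$. We need an existence statement in which the initial form is closed only on an open set, and the injectivity radius plays no role.

\begin{pr}\label{short}
There are $\delta_0,\tau>0$ and constants $K_j\ge1$ with the following property. Let $\Theta$ be a section of $\U$ on a compact manifold $M$, with
\[
|\nu|+|\nabla\Theta|+|\nabla^2\Theta|+|R|+|\nabla R|+|\nabla^2R|\le\delta_0 .
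\]
Suppose $d\Theta=0$ on an open set $W$, and let $W'$ be the set of points at distance more than $2$ from $M\setminus W$. Then \eqref{eq:flow} has a closed solution on $W'\times[0,\tau]$, with $\Psi(0)=\Theta$ and $|\nu|\le\eps_1$, such that for every $j$:
\begin{enumerate}
\item[(i)] $|\nabla^j\Psi|+|\nabla^jR|\le K_j$ at time $\tau$;
\item[(ii)] at all times, $|\nabla^j\Psi|+|\nabla^jR|$ is bounded in terms of $j$ and of the initial bounds for $|\nabla^i\Theta|+|\nabla^iR|$ on $W$, $i\le j+4$.
\end{enumerate}
\end{pr}

\begin{proof}
\emph{The background metric.} Let $h$ be the Ricci flow of the metric $g$ of $\Theta$ at time $1$, which exists for small $\delta_0$. We use Shi's estimates, including their local version with initial derivative bounds \cite[Chapter 3]{mt}. They give universal bounds on all derivatives of the curvature of $h$. They also give
\[
|h-g|+|\nabla_h\Theta|+|\nabla^2_h\Theta|\le C\delta_0 .
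\]
Finally, at a fixed distance from $M\setminus W$, they bound $\nabla_h^i\Theta$ for $i\le j+4$ in terms of the data in (ii). H\"older norms, with exponent $1/2$, are taken after pulling back to unit balls in the tangent spaces by the exponential maps of $h$. In these charts $h$ has universal bounds of every order.

\emph{The gauge.} Following DeTurck's method, define a vector field $X=X(\Psi)$ by $h(X,Y)=-\ip{d_h^*\Psi}{\iota_Y\Psi}_h$, and put $B(\Psi)=-d^*\sigma(\Psi)+\iota_X\Psi$. This expression is linear in $\nabla_h\Psi$, with coefficients depending smoothly on $\Psi$. Consider the following equations, for a $7$-form $\beta$ and an $8$-form $\widetilde\Psi$:
\begin{align}
\partial_t\beta&=B(\Theta+d\beta)-dd_h^*\beta,\qquad\beta(0)=0,\label{pot}\\
\partial_t\widetilde\Psi&=dB(\widetilde\Psi)-d_h^*d\widetilde\Psi.\label{deturck}
\end{align}
We claim that both are strongly parabolic near $\Theta$, for small $\delta_0$. It is enough to check this at $\Phi_0$, with $h$ Euclidean. Let $|\xi|=1$, and let $p$ be the adjoint of $Y\mapsto\iota_Y\Phi_0$, so that $\|p\|\le1$. Write $\beta=\beta'+\beta''$ with $\beta'=\iota_\xi(\xi\wedge\beta)$, and $\phi=\phi'+\phi''$ with $\phi'=\xi\wedge\iota_\xi\phi$. The quadratic forms of the two symbols are
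\begin{align*}
|\pi(\xi\wedge\beta')|^2+\ip{p\beta'}{p\beta}+|\beta''|^2&\ge\tfrac12\big(|\pi(\xi\wedge\beta')|^2+|p\beta'|^2+|\beta''|^2\big),\\
\ip{\pi\phi}{\phi'}+|p\,\iota_\xi\phi'|^2+|\phi''|^2&\ge\tfrac12\big(|\pi\phi'|^2+|p\,\iota_\xi\phi'|^2+|\phi''|^2\big).
\end{align*}
If $\pi\phi'=0$, Lemma~\ref{elliptic} gives $\phi'=\xi\wedge\iota_Y\Phi_0$, and then $|\phi'|^2=\ip{p\,\iota_\xi\phi'}Y$. So the second form is positive definite. Taking $\phi'=\xi\wedge\beta'$, so is the first.

\emph{Existence.} Write \eqref{pot} as $\mathcal P\beta=B(\Theta)+Q(\beta)$, where $\mathcal P$ is the linearization at $\beta=0$ and $Q$ is quadratically small. For $\beta(0)=0$ and $\tau\le1$, the local Schauder estimates for parabolic systems \cite{so} give
\[
\|\beta\|_{C^{2,1/2}}\le C\big(\|\mathcal P\beta\|_{C^{0,1/2}}+\sup|\beta|\big)
\]
in the parabolic norms on $M\times[0,\tau]$. Since $\sup|\beta|\le\tau\sup|\partial_t\beta|$, the last term is absorbed for a universal $\tau$. For small $\delta_0$, the contraction principle now gives a solution of \eqref{pot} with norm at most $C\delta_0$. It is smooth by parabolic regularity.

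\emph{Estimates.} On $W$ the form $\widetilde\Psi=\Theta+d\beta$ is closed and solves \eqref{deturck}. This system has the form $\partial_t\widetilde\Psi=a(\widetilde\Psi)\nabla_h^2\widetilde\Psi+b(\widetilde\Psi)(\nabla_h\widetilde\Psi,\nabla_h\widetilde\Psi)$, and both $\widetilde\Psi$ and $\nabla_h\widetilde\Psi$ have bounded H\"older norms. Repeated use of the interior Schauder estimates gives (i) for $\widetilde\Psi$, within distance $1$ of $W'$. The estimates up to the initial time give (ii) there. Let $f_t$ be the flow of $-X$, which moves points by at most $C\delta_0$. As $d\iota_X\widetilde\Psi=\mathcal L_X\widetilde\Psi$ on $W$, the form $\Psi(t)=f_t^*\widetilde\Psi(t)$ solves \eqref{eq:flow} on $W'$. The bounds (i) and (ii) are invariant under diffeomorphisms.
\end{proof}

\section{Large scales}\label{scales}

We now apply Proposition~\ref{short} at the scales $r_k=2^kr_0$. The scale at which curvature appears need not be the same at all points, so the flow is stopped by a cutoff depending on $s$. We fix $\theta=1/100$.

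\begin{pr}\label{alternative}
For every sufficiently small $\eta>0$ there is $\eps>0$ with the following property. If a compact manifold $M$ carries a closed section $\Psi_0$ of $\U$ with $|\nu|\le\eps$, then one of the following holds.
\begin{enumerate}
\item[(A)] For one choice of the sign, $M$ has a $\Spin9$-structure with
\[
|R\mp R_\Phi|+\sum_{j=1}^6|\nabla^j\Phi|\le C\eta .
\]
\item[(B)] There are $r_0>0$ and closed sections $\Psi_k$ of $\U$, cohomologous to $\Psi_0$, whose metrics $g_k$ are $2^{\theta k}$-bi-Lipschitz to $g_0$. For large $k$ they satisfy $|\nu|\le\eta$ and
\[
r_k|\nabla\Psi_k|+\sum_{j=0}^4r_k^{j+2}|\nabla^jR|\le C,\qquad r_k=2^kr_0 .
\]
\end{enumerate}
\end{pr}

\begin{proof}
Fix $0<a\le1/100$ with $10a|R_0|\le\delta_0/2$. Put $t_0=0$ and $t_{k+1}=t_k+\tau r_k^2$. We construct closed sections $\Psi_k$ on $M$, all in the class of $\Psi_0$. With $s_k$ the function $s$ of $\Psi_k$, set
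\[
y_k=r_k^2|s_k|/a,\qquad\varrho_k=r_k\max(1,y_k)^{-1/2}.
\]
The inductive hypotheses are the following.
\begin{enumerate}
\item[(H1)] On $M$, the form $\Psi_k$ satisfies $|\nu|\le\eta$ and $\varrho_k^j|\nabla^j\Psi_k|\le\eta$ for $1\le j\le8$.
\item[(H2)] The metrics $g_i$ and $g_{i+1}$ are $2^\theta$-bi-Lipschitz for $i<k$.
\item[(H3)] On $\{y_k<10\}$ we have $r_k^j|\nabla^j\Psi_k|+r_k^{j+2}|\nabla^jR|\le2^{j+2}K_j$ for $j\le20$.
\item[(H4)] On $\{y_k<10\}\times[0,t_k]$ there is a closed solution $\Psi(t)$ of \eqref{eq:flow}, piecewise smooth in $t$, with $\Psi(t_i)=\Psi_i$. For $t_i\le t\le t_{i+1}$ it satisfies
\begin{equation}\label{bounds}
|\nu|\le\eps_1,\qquad r_i^j|\nabla^j\Psi|+r_i^{j+2}|\nabla^jR|\le C_*\quad(j\le14).
\end{equation}
\end{enumerate}
Here $C_*$ is the universal constant which Proposition~\ref{short}(ii) derives from the bounds in (H3). For $k=0$ the hypotheses hold if $\eps\le\eta$ and $r_0$ is small enough, depending on $\Psi_0$. No constant below depends on $r_0$, $k$ or $\eta$.

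Assume the hypotheses for $k$, and write $r=r_k$, $y=y_k$. By \eqref{small}, $|dy|\le C\eta/r$ on $\{y\le20\}$. Hence, with $\Lambda=c/\eta$,
\begin{equation}\label{levels}
\mathrm{dist}_{g_k}\big(\{y\le b\},\{y\ge b+1\}\big)>\Lambda r\qquad(0\le b\le10).
\end{equation}
Also, the sectional curvatures on $\{y\le10\}$ are at most $r^{-2}$ in absolute value.

\emph{Step 1: extension of the flow.} Fix a smooth function $f$, equal to $1$ on $[0,10]$ and to the identity on $[20,\infty)$, with $\frac1{10}\max(1,y)\le f(y)\le\max(1,y)$. The form $\Theta=f(y)^4\Psi_k$ has metric $f(y)g_k$. By \eqref{small}, $\varrho_k^j|\nabla^j\log f(y)|\le C\eta$ for $1\le j\le6$. The formulas for a conformal change then show that $\Theta$, rescaled so that $r=1$, has $|R|\le10a|R_0|+C\eta$. The other quantities in the hypothesis of Proposition~\ref{short} are at most $C\eta$. So the proposition applies, with $W=\{y<10\}$. It extends $\Psi(t)$ to $\{y<9\}\times[0,t_{k+1}]$, and \eqref{bounds} holds also for $i=k$.

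In particular, for $i\le k$ and $t_i\le t\le t_{i+1}$, we have $|d^*\sigma|\le C/r_i$ and $|\partial_tg|\le C/r_i^2$ on $\{y<9\}$. By (H2), the metric $g(t)$ is there $C2^{\theta(k-i)}$-bi-Lipschitz to $g_k$.

\emph{Step 2: comparison with time zero.} Let $x\in\{y<8\}$, let $\rho$ be the $g_k$-distance from $x$, and let $v$ be the $g_k$-volume of $\{\rho\le r\}$. The ball $\mathcal B=\{\rho\le\Lambda r\}$ lies in $\{y<9\}$. The Bishop--Gromov inequality gives
\[
\int_{\mathcal B}e^{-20\rho/r}\vol_{g_k}\le Cv,\qquad e^{-20\Lambda}\vol_{g_k}(\mathcal B)\le Ce^{-5\Lambda}v .
\]
Consider the time-independent Lipschitz function $\varphi=\max(e^{-10\rho/r}-e^{-10\Lambda},0)$, and put
\[
E(t)=\int\varphi^2e(\Psi(t)),\qquad V(t)=\int\varphi^2\,\Psi(t)\wedge\Psi(t).
\]
Integrating by parts, from \eqref{sigma} and \eqref{eq:flow} we get
\begin{align*}
E'&=\int\big(-\varphi^2|d^*\sigma|^2+2\varphi\ip{\iota_{\nabla\varphi}\sigma}{d^*\sigma}\big)\vol\le\int|d\varphi|^2|\sigma|^2\vol,\\
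V'&=4\int\varphi\,d\varphi\wedge d^*\sigma\wedge\Psi .
\end{align*}
No curvature term occurs in these formulas. For $t_i\le t\le t_{i+1}$ put $w_i=2^{\theta(k-i)}$. On $\mathcal B$ we have $|d\varphi|\le Cw_ir^{-1}(\varphi+e^{-10\Lambda})$ and $\vol_{g(t)}\le Cw_i^{16}\vol_{g_k}$. Since $|\sigma|\le C|\nu|\le C$, it follows that
\[
E'\le\frac{Cw_i^{18}}{r^2}\big(E+e^{-5\Lambda}v\big),\qquad|V'|\le\frac{Cw_i^{17}}{r\,r_i}(V+v).
\]
The integrals of the two coefficients over $[0,t_{k+1}]$ are at most
\[
C\sum_{i\le k}2^{(18\theta-2)(k-i)}\qquad\text{and}\qquad C\sum_{i\le k}2^{(17\theta-1)(k-i)},
\]
which are bounded independently of $k$. Gronwall's inequality, applied backwards from $t_k$, gives $V(0)\le C(V(t_k)+v)\le Cv$. Hence $E(0)\le C\eps^2v$. We now choose $\eps=e^{-3\Lambda}$. Gronwall's inequality, applied forwards, gives
\begin{equation}\label{energy}
E(t)\le Ce^{-5\Lambda}v\qquad(0\le t\le t_{k+1}).
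\end{equation}

\emph{Step 3: pointwise estimates.} Let $t_k\le t\le t_{k+1}$, and let $n=|\nu(x,t)|$. By \eqref{bounds}, $|\nu|\ge n/2$ on the ball $\{\rho\le cnr\}$. This ball has volume at least $cn^{16}v$, again by Bishop--Gromov. So \eqref{energy} gives $n^{18}\le Ce^{-5\Lambda}$, and this holds throughout $\{y<8\}$.

We interpolate between this bound and \eqref{bounds}. The interpolation inequalities for sup norms follow from Taylor's formula along geodesics, and so have universal constants. On $\{y<7\}$ we obtain $r^j|\nabla^j\nu|\le C\omega$ for $j\le12$, where
\[
\omega=e^{-c/\eta}.
\]
Since $\Psi$ is closed, $\nabla\Phi=-\ell_1(d\nu)$. Therefore, on $\{y<7\}\times[t_k,t_{k+1}]$,
\begin{equation}\label{omega}
|\nu|+\sum_{j=1}^{12}r^j\big(|\nabla^j\Psi|+|\nabla^j\sigma|\big)\le C\omega .
\end{equation}

\emph{Step 4: the cutoff.} Put $\beta=-\int_{t_k}^{t_{k+1}}d^*\sigma\,dt$, so that $\Psi(t_{k+1})=\Psi_k+d\beta$. By \eqref{omega}, $r^{j+2}|\nabla^j\partial_tg|\le C\omega$ for $j\le10$. This allows us to replace the covariant derivatives of $g(t)$ by those of $g_k$, and gives $r^{j-1}|\nabla_{g_k}^j\beta|\le C\omega$ for $j\le9$ on $\{y<7\}$. Fix a smooth function $\chi$, equal to $1$ on $[0,5]$ and to $0$ on $[6,\infty)$, and define on all of $M$
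\[
\Psi_{k+1}=\Psi_k+d\big(\chi(y)\beta\big).
\]
The derivatives of $\chi(y)$ are controlled by (H3). So $r^j|\nabla_{g_k}^j(\Psi_{k+1}-\Psi_k)|\le C\omega$ for $j\le8$. For small $\eta$ this gives (H2), and also $|y_{k+1}-4y|\le C\omega$.

On $\{y<7\}$, hypothesis (H1) for $k+1$ follows from this estimate and from \eqref{omega} at time $t_k$, because $\varrho_{k+1}\le2r$ and $C\omega\le\eta$ for small $\eta$. On $\{y>6\}$ we have $\Psi_{k+1}=\Psi_k$ and $\varrho_{k+1}=\varrho_k$, so (H1) persists. Finally $\{y_{k+1}<10\}\subset\{y<5\}$, and there $\Psi_{k+1}=\Psi(t_{k+1})$. This gives (H4), while (H3) follows from Proposition~\ref{short}(i). The induction is complete.

\emph{Step 5: the alternative.} Suppose that $y_k\ge1$ everywhere, for some $k$. Then $s_k$ has constant sign and $\varrho_k^2|s_k|=a$. If $\Phi_k$ is the $\Spin9$-structure of $\Psi_k$, then \eqref{small} shows that $s_k^4\Phi_k$, whose metric is $|s_k|g_k$, satisfies (A).

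Otherwise, for every $k$ there is a point where $y_k<1$. By (H2), $\mathrm{diam}(g_k)\le2^{\theta k}\mathrm{diam}(g_0)=o(r_k)$. So \eqref{levels} gives $y_k<2$ on $M$ for large $k$, and (B) follows from (H1) and \eqref{small}.
\end{proof}

\section{The three models}\label{models}

\subsection*{The flat case}

\begin{pr}\label{flat}
In case \textup{(B)} of Proposition~\ref{alternative}, $M$ admits a flat metric with a parallel $\Spin9$-structure.
\end{pr}

\begin{proof}
We have $\mathrm{diam}(g_k)=o(r_k)$, so $M$ is almost flat. By the theorem of Gromov and Ruh \cite{gr}, \cite{ru}, it is diffeomorphic to an infranilmanifold. In the universal cover, a $g_0$-ball of radius $2^{-\theta k}r_k$ lies in a $g_k$-ball of radius $r_k$. Its $g_0$-volume is thus at most $C2^{16\theta k}r_k^{16}$. So the degree of growth of $\pi_1(M)$ is at most $16(1+\theta)/(1-\theta)<17$. A lattice in a non-abelian simply connected nilpotent group of dimension $16$ has degree of growth at least $17$, by the formula in \cite{bass}. Hence $M$ is diffeomorphic to a flat manifold $\RR^{16}/\Gamma$.

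Let $T$ be the quotient of $\RR^{16}$ by the translations in $\Gamma$. The class of $\Psi_0$ in $H^8(T;\RR)=\Lambda^8H^1(T;\RR)$ is represented by a constant form $\Psi_\infty$, which is $\Gamma$-invariant. It suffices to prove that $\Psi_\infty\in\U$, since its component $\Phi$ then descends to a parallel structure on $\RR^{16}/\Gamma$.

Interior elliptic estimates in exponential charts show that every $g_k$-harmonic $1$-form $\zeta$ on $T$ satisfies $|\nabla\zeta|\le Cr_k^{-1}\sup|\zeta|$. Since $\mathrm{diam}(T,g_k)=o(r_k)$, the pointwise inner products of such forms are almost constant. So there is a basis $\zeta_1,\dots,\zeta_{16}$ of harmonic forms which is pointwise orthonormal up to $o(1)$. The coefficients of $\Psi_k$ in this coframe have gradient $O(1/r_k)$, hence oscillation $o(1)$. Their averages with respect to $\zeta_1\wedge\dots\wedge\zeta_{16}$ are the coefficients of $[\Psi_k]=[\Psi_\infty]$ in the basis $[\zeta_i]$. Thus, up to a linear isomorphism, $\Psi_\infty$ is $o(1)$-close to a value of $\Psi_k$. As $|\nu|\le\eta$ for $\Psi_k$, we get $\Psi_\infty\in\U$.
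\end{proof}

\subsection*{The Cayley planes}

In negative curvature we have no bound on the diameter, and all estimates must be uniform. Let $L=\nabla^*\nabla-2\mathring R$, acting on symmetric $2$-tensors. If $\Ric=-36g$, Koiso's inequality \cite[12.H]{besse} reads $\|\nabla u\|^2\ge36\|u\|^2+\ip{\mathring Ru}u$, in the $L^2$ norm. So, whenever $\mathring R\le5$,
\begin{equation}\label{koiso}
\ip{Lu}u\ge31\|u\|^2 .
\end{equation}
By \eqref{ring} this applies to curvature tensors close to $-R_0$. The next lemma is known from the work of O.~Biquard \cite{bi} and of Bamler \cite{ba}. We include a short proof.

\begin{lm}\label{liouville}
A bounded solution of $Lu=0$ on $\OH$ is zero.
\end{lm}

\begin{proof}
Suppose $u(o)\neq0$. After a projection, we may assume that $u$ is isotypic under the stabilizer $K=\Spin9$ of $o$. Choose a unit vector $\xi$ with $\I_9\xi=\xi$, and use the frames $k\exp(r\xi)$ to regard $u$ as a function of $(k,r)$. The vectors $e_\alpha=J_{\alpha9}\xi$, $\alpha\le8$, are orthonormal and tangent to the geodesic spheres. Since $\mathrm{Ad}(\exp(-r\xi))J_{\alpha9}=\cosh r\,J_{\alpha9}+\sinh r\,e_\alpha$, we have
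\[
\sinh r\,\nabla_{e_\alpha}u=\partial_\alpha u+\cosh r\,[J_{\alpha9},u],
\]
where $\partial_\alpha$ is the left-invariant derivative on $K$ along $J_{\alpha9}$. The operators $\partial_\alpha$ are bounded on an isotypic subspace of $L^2(K)$. The operator $-\sum_\alpha\mathrm{ad}(J_{\alpha9})^2$ multiplies $\I_S$ by $4|S|$ or by $4(9-|S|)$. Adding $-2\mathring R=2\mathring R_0$ to it, we get by \eqref{ring} an operator which is at least $8$.

Let $q(r)^2$ be the mean of $|u|^2$ on the sphere of radius $r$, and let $H=8\coth r+14\coth2r$ be the mean curvature of this sphere. Averaging $\ip{Lu}u=0$ gives $q''+Hq'\ge7q$ for large $r$, wherever $q>0$. For large $r$ we have $22\le H\le23$, so $e^{-12r}$ and $e^{r/4}$ satisfy the opposite inequality. Since $q$ is bounded, the maximum principle gives a constant $b$ such that $q\le be^{-12r}+b'e^{r/4}$ for every $b'>0$. The volume grows like $e^{22r}$, so $u\in L^2$. Then \eqref{koiso}, with the usual cutoff argument, gives $u=0$.
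\end{proof}

\begin{pr}\label{cayley}
There is $\eta_0>0$ such that a compact manifold with a $\Spin9$-structure satisfying $|R\mp R_\Phi|+\sum_{j=1}^6|\nabla^j\Phi|\le\eta_0$ admits a parallel $\Spin9$-structure.
\end{pr}

\begin{proof}
Take a sequence of such manifolds, with a fixed sign and with $\eta_0\to0$. We omit the index, and prove the conclusion for a subsequence. By Corollary~\ref{curv}, $\nabla^jR\to0$ uniformly for $1\le j\le4$.

If $R-R_\Phi\to0$, the theorems of Myers, Synge and Klingenberg show that the manifolds are simply connected, with bounded diameter and with injectivity radius bounded below. A subsequence converges in the sense of Cheeger--Gromov. The limit has $\nabla\Phi=0$ and $R=R_\Phi$, so it is $\OP$. Thus the manifolds of the subsequence are eventually diffeomorphic to $\OP$.

Suppose now that $R+R_\Phi\to0$. For any choice of base points, the universal covers subconverge to $\OH$ in $C^3$, in exponential coordinates.

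\emph{Step 1: an Einstein metric.} We claim that $\|u\|_{C^{2,1/2}}\le C\|Lu\|_{C^{0,1/2}}$ eventually, with $C$ independent of the manifold. Otherwise the Schauder estimates give tensors with $\sup|u|=1$ and $Lu\to0$ in $C^{0,1/2}$. Centered at maximum points, they subconverge to a tensor contradicting Lemma~\ref{liouville}. So the self-adjoint operator $L$ has a uniformly bounded inverse.

Let $\mathfrak b_g=\delta_g+\frac12d\,\mathrm{tr}_g$ be the Bianchi operator. Recall that $\mathfrak b\delta^*=\frac12(\nabla^*\nabla-\Ric)$. The map
\[
u\longmapsto\Ric(g+u)+36(g+u)+\delta^*_{g+u}\mathfrak b_gu
\]
has value $o(1)$ and derivative $\frac12L+o(1)$ at $u=0$. It therefore has a zero $u$ which is $o(1)$ in $C^{2,1/2}$, and smooth by ellipticity. Applying $\mathfrak b_{g+u}$ and using $\Ric(g+u)<0$, we find $\mathfrak b_gu=0$.

We rename $g+u$ as $g$. Now $\Ric=-36g$, so all derivatives of $R$ are uniformly bounded. They tend uniformly to zero, since every pointed limit of the universal covers is still $\OH$. The stabilizer of $R_0$ in $\mathrm O(16)$ is $\Spin9$. We can thus define a new structure $\Phi$, with metric $g$, by letting $-R_\Phi$ be the point nearest to $R$ in the orthogonal orbit of $-R_0$. Put
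\[
\kappa=R+R_\Phi,\qquad N=\|\kappa\|_{L^2}+\|\nabla R\|_{L^2}.
\]
As $\Phi$ is an equivariant function of $R$, it suffices to prove that $N=0$ eventually. We say that a tensor is $O(N)$ or $o(N)$ if each of its $L^2$-Sobolev norms is. Elliptic and interpolation estimates in these norms are uniform, since they follow by integration by parts from the curvature bounds. Differentiating the equation $\nabla^*\nabla R=R*R$ of an Einstein metric, we get $\nabla R=O(N)$. Hence also $\nabla\Phi=O(N)$ and $\kappa=O(N)$.

\emph{Step 2: the Cartan curvature is almost exact.} Let $\mathfrak f=\kk\oplus\RR^{16}$ be the Lie algebra of isometries of $\OH$, with $[X,Y]=R_0(X,Y)$ on $\RR^{16}$. Take the $J_{\alpha\beta}$ and the $e_i$ as an orthonormal basis. Then the operators $\rho_i=\mathrm{ad}\,e_i$ are symmetric, and $\sum\rho_i^2$ equals $36$ on $\RR^{16}$ and $16$ on $\kk$.

The $\kk$-part of the Levi-Civita connection and the soldering form add up to an $\mathfrak f$-valued Cartan connection $\varpi$. Its curvature $F$ is $O(N)$, and tends uniformly to zero with all derivatives. Its exterior covariant derivative is $D=d^{\kk}+A$, where $A=\sum e_i\wedge\rho_i$. We have $DF=0$ and $D^2=\mathrm{ad}\,F$. Since the $\rho_i$ are symmetric, the first order mixed terms cancel in $\Delta_D=DD^*+D^*D$, as in the formula of Matsushima and Murakami \cite{mm}. Thus $\Delta_D$ is the sum of the non-negative Laplacian of $d^{\kk}$, of an endomorphism of size $o(1)$, and of
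\[
AA^*+A^*A=\sum_i\rho_i^2+\sum_{i<j}E_{ij}\otimes[\rho_i,\rho_j]=\sum_i\rho_i^2+\sum_JJ\otimes J .
\]
By \eqref{casimir}, this last operator is at least $36-6$ on $\Lambda^2\otimes\RR^{16}$, and at least $16-8$ on $\Lambda^2\otimes\kk$. So eventually $\Delta_D\ge7$ on $2$-forms.

Put $\gamma=\Delta_D^{-1}F$ and $\vartheta=D^*\gamma$. Both are $O(N)$. Since $F-D\vartheta=D^*D\gamma$,
\[
\|F-D\vartheta\|_{L^2}^2=\ip{DF-D^2\vartheta}{D\gamma}=-\ip{[F,\vartheta]}{D\gamma}=o(N^2).
\]
By interpolation, $F=D\vartheta+o(N)$.

\emph{Step 3: conclusion.} Let $\mathcal T(g)$ be any of the natural tensors $\Ric+36g$, $\kappa$, $\nabla R$. For any Cartan connection with small curvature, the Levi-Civita connection of its metric differs from its $\kk$-part by a linear function of $F$. So the components of $\mathcal T$ are a universal smooth function of the $2$-jet of $F$, and this function vanishes at $0$. Let $\ell$ be its linear part. Then $\mathcal T(g)=\ell(F)+o(N)$.

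Apply the same universal formula to $\varpi+t\vartheta$, and differentiate at $t=0$. The curvature has derivative $D\vartheta$, and the metric has a derivative $u=O(N)$. We obtain $\mathcal T'_g(u)=\ell(D\vartheta)+o(N)$, because every other term contains a factor of the jet of $F$. By Step 2,
\begin{equation}\label{linear}
\mathcal T(g)=\mathcal T'_g(u)+o(N).
\end{equation}
As $2\mathfrak b\delta^*=\nabla^*\nabla+36$, we can write $u=u_0+\delta^*Z$, with $\mathfrak bu_0=0$ and $Z=O(N)$. By naturality, $\mathcal T'_g(\delta^*Z)=\frac12\mathcal L_Z\mathcal T(g)=o(N)$. So \eqref{linear} holds with $u_0$ in place of $u$.

For $\mathcal T=\Ric+36g$ this says $0=\frac12Lu_0+o(N)$, whence $u_0=o(N)$ by \eqref{koiso}. For $\mathcal T=\kappa$ and $\mathcal T=\nabla R$ it then gives $N=o(N)$. Hence $N=0$ eventually.
\end{proof}

\section{The main theorem and its corollaries}\label{final}

We can now prove the theorem of the Introduction. Recall that $|\Phi|=1$.

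\begin{te}\label{main}
There is $\eps>0$ with the following property. If $\Phi$ is a $\Spin9$-structure on a compact manifold $M^{16}$, and $|\Psi-\Phi|\le\eps$ for some closed $8$-form $\Psi$, then $M$ admits a parallel $\Spin9$-structure. In particular, $M$ is diffeomorphic to $\OP$, to a compact quotient of $\OH$, or to a flat manifold with holonomy in $\Spin9$.
\end{te}

\begin{proof}
Fix $\eta$ so small that Proposition~\ref{alternative} holds and the bound $C\eta$ in (A) is at most $\eta_0$. For small $\eps$, the form $\Psi$ is a section of $\U$ with $|\nu|\le C\eps$, so that proposition applies. In case (A) we conclude by Proposition~\ref{cayley}, and in case (B) by Proposition~\ref{flat}. The last assertion is the classification in \cite{al} and \cite{bg}.
\end{proof}

Let $\U_\eps\subset\Lambda^8\RR^{16}$ be the open cone swept out by the ball $\{|\Psi-\Phi_0|<\eps\}$ under $\GL$.

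\begin{co}
A compact simply connected $16$-manifold carries a closed $8$-form with values in $\U_\eps$ if and only if it is diffeomorphic to $\OP$.
\end{co}

\begin{re}
On an open manifold with a $\Spin9$-structure, every class in $H^8(M;\RR)$ contains a form with values in $\U_\eps$, by Gromov's $h$-principle for closed forms \cite{em}. So compactness cannot be dropped. On the other hand, $S^3\times S^3\times S^5\times S^5$ has $\Spin9$-structures and classes of degree $8$ with positive square, but has no closed form with values in $\U_\eps$. The proof does not give a numerical value of $\eps$.\hfill\qed
\end{re}

The hypothesis can also be expressed through $\Phi$ alone, as a weak and scale-invariant bound on $d\Phi$.

\begin{co}
Let $\Phi$ be a $\Spin9$-structure on a compact manifold $M^{16}$. If
\[
\Big|\int_Md\Phi\wedge\gamma\Big|\le\frac\eps2\int_M|d\gamma|\,\vol
\]
for every $7$-form $\gamma$, then $M$ admits a parallel $\Spin9$-structure.
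\end{co}

\begin{proof}
By the Hahn--Banach theorem there is a measurable $8$-form $\phi$, with $|\phi|\le\eps/2$, such that $\int(\Phi-\phi)\wedge d\gamma=0$ for all $\gamma$. If $\Delta$ is the Hodge Laplacian, the forms $e^{-t\Delta}(\Phi-\phi)$ are smooth and closed. As $t\to0$ we have $e^{-t\Delta}\Phi\to\Phi$ uniformly, and $|e^{-t\Delta}\phi|\le(1+o(1))\eps/2$ by the maximum principle. So Theorem~\ref{main} applies for small $t$.
\end{proof}

Finally, let $\psi=(\psi_{\alpha\beta})$ be the matrix of K\"ahler forms of the $J_{\alpha\beta}$. On the Cayley planes, the curvature of $V^9$ is a constant multiple of $\psi$. This is how $\Phi$ is related to Pontrjagin classes in \cite{pp}. The following converse allows an arbitrary metric connection.

\begin{co}
There is $\eps'>0$ with the following property. Let $M^{16}$ be compact, with a $\Spin9$-structure. Suppose that $V^9$ has a metric connection whose curvature matrix $\Omega$ satisfies $|\Omega-f\psi|\le\eps'|f|$, for some nowhere vanishing smooth function $f$. Then $M$ admits a parallel $\Spin9$-structure.
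\end{co}

\begin{proof}
The form $\tau_4(\Omega)$ is closed, by Chern--Weil theory. By the main formula of \cite{pp}, $\tau_4(\psi)=c\,\Phi$ with $c>0$. Hence $c^{-1}\tau_4(\Omega)=f^4(\Phi+O(\eps'))$. Apply Theorem~\ref{main} to the $\Spin9$-structure $f^4\Phi$.
\end{proof}

\end{document}
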